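\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thrm}{Theorem}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\MSp}{\mathrm{MSp}}
\newcommand{\cat}{\operatorname{cat}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\F}{\mathbb F_2}
\newcommand{\cA}{\mathcal A_*}
\newcommand{\fb}{\mathfrak b}
\newcommand{\hR}{\widehat R}
\newcommand{\hT}{\widehat T}
\newcommand{\rd}{\overline\Delta}

\title{An Unbounded Gap between the\\
Lusternik-Schnirelmann Category\\ and the Rank of $\Sp(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}

\smallskip\noindent
We prove that $\cat(\Sp(n))\geq n+\log_2n-3\log_2\log_2n-5$. The category of
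$\Sp(n)$ therefore exceeds its rank, which is also its cup length, by an amount
that tends to infinity. The best published lower bound was $n+2$. A
corresponding bound holds for the quaternionic Stiefel manifolds.

\medskip\noindent{\bf AMS Classification numbers}\quad Primary: 55M30\quad
Secondary: 22E20, 55N22, 55T15

\section{Introduction}

A space $X$ has Lusternik-Schnirelmann category $\cat(X)\leq c$ if it is the
union of $c+1$ open sets whose inclusions into $X$ are null-homotopic. On a
closed manifold, the homotopy invariant $\cat(X)+1$ is a lower bound for the
number of critical points of a smooth function \cite{LS}. Ganea's list of
problems \cite{Ganea} opens by asking for the category of Lie groups and
Stiefel manifolds.

For the unitary groups the answer is the rank \cite{Singhof1}. The cohomology
of $\Sp(n)$, like that of $\mathrm U(n)$, is an exterior algebra on $n$
generators, so cup products give $\cat(\Sp(n))\geq n$. Here, however, equality
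fails. Schweitzer \cite{Schw} found $\cat(\Sp(2))=3$, and Singhof
\cite{Singhof2} obtained $\cat(\Sp(n))\geq n+1$ for $n\geq2$.
Fern\'andez-Su\'arez, G\'omez-Tato, Strom and Tanr\'e \cite{FGST} proved that
$\cat(\Sp(3))=5$. Iwase and Mimura \cite{IM} also obtained this value, together
with the bound $\cat(\Sp(n))\geq n+2$ for $n\geq3$. To our knowledge no better
lower bound has been published for any $n$. In the other direction,
Mac\'ias-Virg\'os and Pereira-S\'aez \cite{MP} showed that
$\cat(\Sp(n))\leq n(n+1)/2$.

These results leave open whether the category of $\Sp(n)$ is its rank up to a
bounded correction. We show that it is not.

\begin{thrm}\label{thrm:main}
For every $n\geq2$,
$$
\cat(\Sp(n))\ \geq\ n+\log_2n-3\log_2\log_2n-5 .
$$
In particular, $\cat(\Sp(n))-n$ tends to infinity with $n$.
\end{thrm}

The proof applies equally to the Stiefel manifold $\Sp(n)/\Sp(m)$, whose cup
length is $n-m$. Nishimoto \cite{Nish} showed that its category is $n-m$ when
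$n\leq2m$, and Kishimoto \cite{Kish} gave lower bounds outside this range by
means of generalized cup lengths. The gap turns out to be large as soon as
$n-2m$ is large.

\begin{thrm}\label{thrm:stiefel}
Let $h\geq1$ and $m\geq0$. If $n-2m\geq2^{h+4}h^3$, then
$$
\cat\bigl(\Sp(n)/\Sp(m)\bigr)\ \geq\ n-m+h .
$$
\end{thrm}

We do not determine the exact value of $\cat(\Sp(n))$, and we make no claim
that the logarithm is the true order of the gap.

The lower bounds in \cite{FGST,IM} come from essential reduced diagonals, that
is, from nonzero products. We work in symplectic cobordism, where the squares
of the generators of $\MSp^*(\Sp(n))$ involve Ray's torsion elements
\cite{Ray}. Powers of these elements soon vanish \cite{Bak}, and we do not
exhibit a long nonzero product. Instead we use the fact that a small
categorical cover makes a whole family of products vanish \emph{coherently}.
Such a coherent vanishing is impossible because about $\log_2n$ of the Ray
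elements involved form a regular sequence on a suitable Adams $E_2$-term. No
Adams differential has to be computed. This last step is modelled on the ghost
lemma \cite{Chr} and on the lower bounds for levels of complexes in commutative
algebra \cite{ABIM}. It is carried out in Pstr\k{a}gowski's synthetic spectra
\cite{Pst}.

Section 2 fixes notation and quotes two known theorems. In \S3 we state three
propositions and deduce Theorems \ref{thrm:main} and \ref{thrm:stiefel} from
them. Sections 4, 5 and 6 each prove one of the propositions.

\section{Background}

Homology and cohomology have coefficients in $\F$ unless otherwise stated, and
all colimits are homotopy colimits. Throughout, $R$ denotes the
$E_\infty$-ring spectrum $\MSp$. For a pointed space $Y$ we write $F(Y,R)$ for
the function spectrum, an $R$-module with homotopy groups
$\widetilde R^{-*}(Y)$, and $\rd:Y\to Y\wedge Y$ for the reduced diagonal.
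Tensor products of modules are taken over the ground ring. If $N$ is a module,
$N/a$ is the cofiber of multiplication by $a$.

Let $f:A\to B$ be a map of $R$-modules, or a map in any presentably symmetric
monoidal stable $\infty$-category. For $J\subseteq\{1,\dots,k\}$ let $f(J)$ be
the $k$-fold tensor product with $A$ in the positions belonging to $J$ and $B$
in the others. These objects form a cube, with maps $f(J)\to f(J')$ for
$J\supseteq J'$. The {\bf truncated power} of $f$ is
$$
T_h^k(f)=\operatorname{cofiber}\Bigl(\,\colim_{|J|\geq h}f(J)\longrightarrow
B^{\otimes k}\Bigr).
$$
It is a quotient in the usual fat wedge filtration of a power of a pair. By
construction, $f(J)\to B^{\otimes k}\to T^k_h(f)$ is null when $|J|\geq h$.

\begin{lem}\label{lem:power}
\begin{enumerate}
\item[{\rm(a)}] $T_h^k(f)$ has a finite filtration whose quotients are finite
sums of objects $A^{\otimes j}\otimes(B/A)^{\otimes(k-j)}$ with $0\leq j<h$,
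where $B/A$ is the cofiber of $f$.
\item[{\rm(b)}] There are maps $T_h^k(f)\otimes T_h^l(f)\to T_h^{k+l}(f)$
compatible with the projections from $B^{\otimes(k+l)}$.
\end{enumerate}
\end{lem}

\begin{proof}
The objects $\colim_{|J|\geq j}f(J)$, for $j\geq0$, form the $k$-th tensor
power of the two-step filtered object $A\to B$. Passage to the associated
graded commutes with tensor products, which gives (a). For (b), the fiber of
$B^{\otimes(k+l)}\to T_h^k(f)\otimes T_h^l(f)$ is the colimit of the $f(J)$
over those $J$ which contain at least $h$ of the first $k$ positions or at
least $h$ of the last $l$. All such $J$ have $|J|\geq h$.
\end{proof}

Let $\cA=\F[\xi_1,\xi_2,\dots]$ be the dual Steenrod algebra and let
$\Gamma=\cA/(\xi_1^4,\xi_2^4,\dots)$. We abbreviate $\Ext_\Gamma(\F,N)$ to
$\Ext_\Gamma(N)$, and likewise for other Hopf algebras. The following is due
to Liulevicius \cite{Liu}; see also \cite{Koch}.

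\begin{thmA}
There is an isomorphism of $\cA$-comodule algebras
$H_*(R)\cong\F[\xi_1^4,\xi_2^4,\dots]\otimes P$, where $P$ is a connected
polynomial algebra with trivial coaction, concentrated in degrees divisible
by $4$.
\end{thmA}

By change of rings, the projections $H_*(R)\to P$ and $\cA\to\Gamma$ induce
isomorphisms
\begin{equation}\label{eq:cor}
\Ext_{\cA}(H_*(R)\otimes N)\cong P\otimes\Ext_\Gamma(N),
\end{equation}
natural in the comodule $N$ and compatible with products. In particular the
Adams $E_2$-term of $R$ is the commutative ring
$E=P\otimes\Ext_\Gamma(\F)$. Each $\xi_t^2$ is primitive in $\Gamma$, so we may
define elements and ideals of $E$ by
$$
\beta_t=[\xi_{t+1}^2]\in\Ext^1_\Gamma(\F),\qquad
\fb_t=(\beta_0,\dots,\beta_{t-1})\qquad(t\geq0).
$$

If $Y$ is a spectrum and $c\in\pi_*(Y)$ has zero Hurewicz image in $H_*(Y)$, we
write $\bar c\in\Ext^1_{\cA}(H_*Y)$ for the class of the extension given by the
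homology of its mapping cone. It vanishes if $c$ has Adams filtration at least
$2$. Thus $\bar c\in E$ is defined for every $c\in\pi_*(R)$ of odd degree, and
$\bar\eta=\beta_0$.

We also need the basic properties of synthetic spectra based on mod $2$
homology. They are proved in \cite[\S4]{Pst} and \cite[\S9]{BHS}. We index
bigraded groups by stem and Adams filtration.

\begin{thmB}
There is a presentably symmetric monoidal stable $\infty$-category
$\mathrm{Syn}$, with a symmetric monoidal functor $\nu$ from spectra to
$\mathrm{Syn}$, invertible objects $S^{d,s}=\Sigma^{-s}\nu S^{d+s}$
representing functors $\pi_{d,s}$, and a map $\tau:S^{0,-1}\to S^{0,0}$, with
the following properties.
\begin{enumerate}
\item[{\rm(a)}] $\nu$ preserves those cofiber sequences which induce short
exact sequences in homology.
\item[{\rm(b)}] Inverting $\tau$ is a symmetric monoidal, colimit-preserving
functor to spectra which is left inverse to $\nu$. It induces isomorphisms
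$\pi_{d,s}(\nu Y)\cong\pi_d(Y)$ for $s\leq0$.
\item[{\rm(c)}] $S^{0,0}/\tau$ is a commutative algebra, and there are natural
isomorphisms $\pi_{d,s}(\nu Y/\tau)\cong\Ext_{\cA}^{s,d+s}(H_*Y)$, compatible
with products.
\item[{\rm(d)}] The map $\pi_{d,1}(\nu Y)\to\pi_d(Y)$ is injective. Every $c$
with zero Hurewicz image has a lift $\tilde c\in\pi_{d,1}(\nu Y)$, and
$\tilde c$ reduces modulo $\tau$ to $\bar c$.
\end{enumerate}
\end{thmB}

We write $\Sigma^{d,s}$ for the tensor product with $S^{d,s}$. Note that the
categorical suspension is $\Sigma=\Sigma^{1,-1}$.

\section{Proof of Theorems \ref{thrm:main} and \ref{thrm:stiefel}}

The first proposition turns a bound on the category into a coherent vanishing
statement. It refines the observation that, if $\cat(X)<k+h$, a product of $k$
reduced classes is zero whenever $h$ of them are decomposable.

\begin{prop}\label{prop:cover}
Let $X$ be a connected finite polyhedron with $\cat(X)<k+h$. Let $f:A\to B$ and
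$\mu:B\to F(X,R)$ be maps of $R$-modules such that $\mu\circ f$ factors through
$\rd^*:F(X\wedge X,R)\to F(X,R)$. Then the $k$-fold product
$\mu^k:B^{\otimes k}\to F(X_+,R)$ factors through $T_h^k(f)$.
\end{prop}

Call $f:A\to B$ an {\bf odd matrix} if $A$ and $B$ are finite sums of
suspensions of $R$ and all the entries $c_{ji}\in\pi_*(R)$ of $f$ have odd
degree. Let $x_i$ denote the given basis elements of $B$. We write $M(f)$ for
the $E$-module with generators $x_i$ and relations $\sum_i\bar c_{ji}x_i=0$.

The second proposition provides such a matrix for a Stiefel manifold.

\begin{prop}\label{prop:squares}
Let $X=\Sp(n)/\Sp(m)$. There are classes $x_i\in\widetilde R^{4i-1}(X)$ and an
odd matrix $f=(c_{ji})$, with $m<i,j\leq n$, such that:
\begin{enumerate}
\item[{\rm(a)}] the square-free monomials in the $x_i$ form a basis of $R^*(X)$
over $\pi_*(R)$;
\item[{\rm(b)}] each $\sum_ic_{ji}x_i$ is a sum of products of two reduced
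classes;
\item[{\rm(c)}] if $t\geq1$ and $2^{t+1}\leq n-2m$, then
$\beta_tx_i\in\fb_tM(f)$ for every odd $i$ with $n-2^t<i\leq n$;
\item[{\rm(d)}] if $i=2m+2^t+1\leq n$, then $\bar c_{m+1,i}\equiv\beta_t$
modulo $\fb_t$.
\end{enumerate}
\end{prop}

The third shows that relations as in (c) are incompatible with coherent
vanishing.

\begin{prop}\label{prop:depth}
Let $h,q\geq1$ and let $f:A\to B$ be an odd matrix, with $B$ of rank $k$.
Suppose that the basis of $B$ contains disjoint subsets $L_q,\dots,L_{q+h-1}$,
each with at least $h^2(h+q)$ elements, such that $\beta_tx\in\fb_tM(f)$ for
all $x\in L_t$. Then, for some ordering of the basis, the map
$\iota:\Sigma^dR\to T_h^k(f)$ given by the tensor product of all $k$ basis
elements has no $R$-linear retraction.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thrm:stiefel}]
Let $X=\Sp(n)/\Sp(m)$ and $k=n-m$. Take $f:A\to B$ from Proposition
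\ref{prop:squares}, and let $\mu:B\to F(X,R)$ send the basis of $B$ to the
classes $x_i$.

Let $q$ be the least integer with $2^{q-1}\geq4h^3$. Then $2^q<16h^3$, so
$2^{q+h}\leq n-2m$. Since $2^{h-1}\geq h$ we also have $q\leq3h$, and hence
$h^2(h+q)\leq2^{q-1}$. Put
\begin{align*}
L_q&=\{x_i : i\text{ odd},\ n-2^q<i\leq n\},\\
L_t&=\{x_i : i\text{ odd},\ n-2^t<i\leq n-2^{t-1}\}\qquad(q<t<q+h).
\end{align*}
These sets are disjoint and each has at least $2^{q-1}$ elements. By
Proposition \ref{prop:squares}(c) they satisfy the hypothesis of Proposition
\ref{prop:depth}.

Suppose that $\cat(X)<k+h$. Since $A$ is free, Proposition
\ref{prop:squares}(b) shows that $\mu\circ f$ factors through $\rd^*$.
Proposition \ref{prop:cover} then extends $\mu^k$ to a map
$T_h^k(f)\to F(X_+,R)$. By Proposition \ref{prop:squares}(a) the target is a
free $R$-module, and we may project it onto the summand generated by
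$x_{m+1}\cdots x_n$. For any ordering of the basis of $B$, the resulting map
sends $\iota$ to $\pm1$. This contradicts Proposition \ref{prop:depth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thrm:main}]
Let $h=\lfloor\log_2n-3\log_2\log_2n-4\rfloor$. It suffices to show that
$\cat(\Sp(n))\geq n+h$. For $h\leq0$ this follows from the cup length. For
$h\geq1$ we have $h\leq\log_2n$, so $2^{h+4}h^3\leq n$, and Theorem
\ref{thrm:stiefel} applies with $m=0$.
\end{proof}

\section{Proof of Proposition \ref{prop:cover}}

Put $c=k+h-1$. We first show that for any $N$ there are $N$ subpolyhedra of
$X$, each contractible in $X$, such that every point lies outside at most $c$
of them. This is Ostrand's trick \cite{Ost}; see \cite{Dra} for its use in
category theory.

A partition of unity subordinate to a categorical cover $V_0,\dots,V_c$ gives a
map $\rho$ from $X$ to the simplex $\Delta^c$, with coordinates
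$t_0,\dots,t_c$. Fix a small $\delta>0$. For $1\leq i\leq N$ let
$H_i\subseteq\Delta^c$ be the set on which at least one of $t_1,\dots,t_c$ lies
in $\delta(\mathbb Z+i/N)$. Every point lies in at most $c$ of the $H_i$. The
complement of $H_i$ is a finite disjoint union of small open sets, on each of
which some coordinate is positive. So $O_i=\rho^{-1}(\Delta^c\setminus H_i)$ is
a disjoint union of open sets, each contained in some $V_a$. As $X$ is
connected, $O_i$ is contractible in $X$. Choose a triangulation so fine that
each simplex is contained in all but at most $c$ of the $O_i$. The union of the
closed simplices contained in $O_i$ is then the $i$-th subpolyhedron.

Take $N=2k$, and call the subpolyhedra $U_1,U_1',\dots,U_k,U_k'$. Choose maps
$g_i,g_i':X\to X$, freely homotopic to the identity, which send $U_i$ and
$U_i'$ respectively to the basepoint. Put
$$
Y_i=X/U_i,\qquad Y_i'=X/(U_i\cup U_i'),
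$$
with the convention $X/\emptyset=X_+$. We have pointed maps $g_i:Y_i\to X$ and
$$
e_i:Y_i'\to X\wedge X,\qquad e_i(x)=g_i(x)\wedge g_i'(x).
$$
If $G_s$ is a homotopy from $g_i'$ to $g_i$, then $x\mapsto g_i(x)\wedge G_s(x)$
is well defined on $Y_i$. It is a pointed homotopy from the composite
$Y_i\to Y_i'\to X\wedge X$ to $\rd\circ g_i$. Writing
$\mu\circ f\simeq\rd^*\circ\mu'$, we obtain for each $i$ a homotopy commutative
square of $R$-modules
$$
\begin{array}{ccc}
A&\xrightarrow{\ e_i^*\mu'\ }&F(Y_i',R)\\[2pt]
{\scriptstyle f}\big\downarrow\phantom{\scriptstyle f}&&\big\downarrow\\[2pt]
B&\xrightarrow{\ g_i^*\mu\ }&F(Y_i,R).
\end{array}
$$
Fix a homotopy in each square.

For $J\subseteq\{1,\dots,k\}$ let $Y(J)$ be the smash product with $Y_i'$ in the
positions $i\in J$ and $Y_i$ in the others. The quotient maps make this a
strictly commutative cube of spaces. The tensor product of the $k$ squares,
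followed by the external product, is a map of cubes $f(J)\to F(Y(J),R)$. Let
$\Delta:X_+\to Y(\emptyset)$ be the diagonal. Since each $g_i$ is homotopic to
the identity, the composite
$$
B^{\otimes k}=f(\emptyset)\longrightarrow F(Y(\emptyset),R)
\xrightarrow{\ \Delta^*\ }F(X_+,R)
$$
is $\mu^k$.

If a point of $X$ does not map to the basepoint of $Y(J)$, it lies outside all
the $U_i$ and outside the $U_i'$ with $i\in J$. For $|J|\geq h$ this is
impossible, because $k+h>c$. So the cone $X_+\to Y(J)$, indexed by the sets with
$|J|\geq h$, factors strictly through a point. It follows that
$$
\colim_{|J|\geq h}F(Y(J),R)\longrightarrow F(X_+,R)
$$
is null. Hence $\mu^k$ is null on $\colim_{|J|\geq h}f(J)$, and it factors
through $T_h^k(f)$.\qed

\section{Proof of Proposition \ref{prop:squares}}

We compute the squares of the generators by restricting them to the
quasi-projective space $Q=Q_n\subseteq\Sp(n)$; see \cite{James}. This is the
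Thom space of the $3$-plane bundle $\ad$ over $\mathbb HP^{n-1}$ associated with
the adjoint representation of $\Sp(1)$. The calculation is a form of the known
relation between the Euler class of $\ad$ and Ray's elements \cite{Ray,GR}. We
give a direct argument for the part that we need.

\smallskip\emph{Proof of {\rm(a)}.}
The ring $H^*(X;\mathbb Z)$ is exterior on generators of degrees $4i-1$, for
$m<i\leq n$. They pull back to a basis of
$\widetilde H^*(Q_n/Q_m;\mathbb Z)$. For $i>m$ the symplectic Pontryagin class
$\wp_i\in R^{4i}(B\Sp(n))$ vanishes on $B\Sp(m)$. It therefore suspends, in the
fibration $X\to B\Sp(m)\to B\Sp(n)$, to a class in $\widetilde R^{4i-1}(X)$
which reduces to an exterior generator. By the Atiyah-Hirzebruch spectral
sequence, any classes with such reductions satisfy (a), and they restrict to a
basis of $\widetilde R^*(Q_n/Q_m)$.

Let $y\in R^4(\mathbb HP^{n-1})$ be the first Pontryagin class of the
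tautological bundle. Let $v\in\widetilde R^3(Q)$ be the restriction to $Q$ of
the cohomology suspension of $\wp_1$. It is a Thom class for $\ad$. The elements
$y^{i-1}v$ with $m<i\leq n$ form a basis of
$\widetilde R^*(Q_n/Q_m)\subseteq\widetilde R^*(Q)$. After a linear change of
basis over $\pi_*(R)$, which alters the integral reductions only by signs, we
obtain classes $x_i$ satisfying (a) and
$$
x_i|_Q=y^{i-1}v .
$$

\smallskip\emph{Proof of {\rm(b)}.}
Expand the square of $x_j$ in the basis of square-free monomials $x_I$:
\begin{equation}\label{eq:square}
x_j^2=\sum_ic_{ji}\,x_i+\sum_{|I|\geq2}c_{jI}\,x_I .
\end{equation}
The coefficient $c_{ji}$ has degree $4(i-2j)+1$. This defines an odd matrix $f$
for which (b) holds.

\smallskip\emph{Proof of {\rm(c)}.}
Let $w\in H^4(\mathbb HP^{n-1})$ be the generator and
$u\in\widetilde H^3(Q)$ the Thom class. The Stiefel-Whitney classes of $\ad$
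vanish, and the coaction on $w$ involves only fourth powers. So $\Gamma$ coacts
trivially on $\widetilde H^*(Q)$, and by \eqref{eq:cor} the Adams $E_2$-term of
$F(Q,R)$ is $E[w]/(w^n)\cdot u$. The Hurewicz image of $x_i|_Q$, regarded as an
element of $\Ext^0$, has the form $\lambda_iu$ with
$$
\lambda_i=w^{i-1}+(\text{higher powers of }w)\in P[w]/(w^n).
$$

We claim that \emph{for odd $i$, only even powers of $w$ occur in $\lambda_i$.}
Write the Hurewicz image of $y$ as $\sum_{e\geq0}\gamma_ew^{e+1}$, with
$\gamma_e\in H_{4e}(R)$. By the splitting principle, that of $\wp_1$ is
$\sum_e\gamma_es_{e+1}$, where $s_{e+1}\in H^*(B\Sp(n))$ is the power sum.
Newton's formula shows that $s_{e+1}$ is decomposable mod $2$ when $e$ is odd,
and the cohomology suspension kills decomposables. So the Hurewicz image of $v$
involves only the classes $w^eu$ with $e$ even. For odd $i$ the image of
$y^{i-1}$ is a square in a ring of characteristic $2$, and the claim follows.

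Let $Q'$ be the Thom space of $\ad\oplus\ad$. The reduced diagonal of $Q$
factors as
$$
Q\xrightarrow{\ \zeta\ }Q'\longrightarrow Q\wedge Q,
$$
where $\zeta$ is homotopic to the inclusion of one summand. The external square
of $x_j|_Q$ pulls back to a class on $Q'$ with Hurewicz image $\lambda_j^2u^2$,
where $u^2$ stands for the Thom class of $Q'$.

The sphere bundle of $\ad$ is $\mathbb CP^{2n-1}$. Hence the cofiber of $\zeta$
is $\Sigma D$, where $D$ is the Thom space of the pullback of $\ad$ to
$\mathbb CP^{2n-1}$. If $\chi\in H^2(\mathbb CP^{2n-1})$ is the generator, then
$\chi^2=w$, and we have a short exact sequence
$$
0\to\widetilde H^*(Q)\to\widetilde H^*(D)\to\widetilde H^{*+1}(Q')\to0,
\qquad w^e\chi u\mapsto w^eu^2 .
$$
Milnor's formula $\chi\mapsto\sum_t\chi^{2^t}\otimes\xi_t^2$ shows that the
$\Gamma$-coaction on the middle term is
$$
w^e\chi u\longmapsto w^e\chi u\otimes1+
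\sum_{t\geq0}w^{e+2^t}u\otimes\xi_{t+1}^2 .
$$
(The classes $\xi_t^2$ are self-conjugate in $\Gamma$, so the side on which the
coaction is written does not matter.) The connecting homomorphism from $\Ext^0$
to $\Ext^1$ therefore sends $w^eu^2$ to $w^e\varepsilon u$, where
$$
\varepsilon=\sum_{t\geq0}\beta_t\,w^{2^t}.
$$
Since $\zeta$ is zero in cohomology, its effect on classes of Adams filtration
zero is given by this connecting homomorphism. Thus
$\overline{x_j^2|_Q}=\lambda_j^2\,\varepsilon u$.

Now restrict \eqref{eq:square} to $Q$. Every element of $\widetilde H^*(X)$ has
square zero, so $x_j^2$ has zero Hurewicz image in $H_*(R)\otimes H^*(X)$. The
images of the $x_I$ form a basis of this module over $H_*(R)$, so every $c_{jI}$
has positive Adams filtration. So does $x_I|_Q$ for $|I|\geq2$, because products
vanish in $\widetilde H^*(Q)$. The second sum in \eqref{eq:square} therefore
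restricts to a class of filtration at least $2$, and we obtain
\begin{equation}\label{eq:linear}
\sum_i\bar c_{ji}\,\lambda_i=\lambda_j^2\,\varepsilon
\qquad\text{in }E[w]/(w^n).
\end{equation}

The $\lambda_i$ with $m<i\leq n$ form an $E$-basis of $w^mE[w]/(w^n)$. Their
squares have the same $E$-span as the powers $w^e$ with $e$ even and $e\geq2m$.
Consequently $x_i\mapsto\lambda_i$ identifies $M(f)$ with the quotient of
$w^mE[w]/(w^n)$ by the $E$-span of the elements
$$
w^e\varepsilon,\qquad e\text{ even},\quad e\geq2m .
$$

Let $t$ and $i$ be as in (c). By the claim, $\lambda_i$ is a combination of
powers $w^e$ with $e$ even and $e\geq n-2^t$. For such an $e$, the number
$e-2^t$ is even and at least $2m$. So in $M(f)$ we have
$$
0=w^{e-2^t}\varepsilon=\beta_tw^e+\sum_{s<t}\beta_s\,w^{e-2^t+2^s};
$$
the terms with $s>t$ vanish because $e+2^t\geq n$. This proves (c).

\smallskip\emph{Proof of {\rm(d)}.}
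Modulo $\fb_t$, the lowest term of $\lambda_{m+1}^2\varepsilon$ is
$\beta_tw^{2m+2^t}$. Since the lowest term of $\lambda_i$ is $w^{i-1}$, the
assertion follows from \eqref{eq:linear}.\qed

\section{Proof of Proposition \ref{prop:depth}}

We work with modules over $\hR=\nu R$, so that $\pi_{*,*}(\hR/\tau)=E$.
Bigraded suspensions are omitted where they play no role.

Lifting the entries of $f$ by Theorem B(d) gives a map
$\hat f:\widehat A\to\widehat B$. Here $\widehat A$ is a sum of modules
$\Sigma^{*,1}\hR$ and $\widehat B$ is a sum of modules $\Sigma^{*,0}\hR$. Write
$\hT^l=T_h^l(\hat f)$. Inverting $\tau$ turns $\hT^l$ into $T^l_h(f)$. An
ordering of the basis gives a class $\hat\iota\in\pi_{d,0}(\hT^k)$ which lifts
$\iota$.

Put $a_0=\tilde\eta$. By Proposition \ref{prop:squares}(d), applied with $m=0$
and $n$ large, there are elements $a_t\in\pi_{*,1}(\hR)$ for all $t\geq1$ whose
reductions $\bar a_t\in E$ are congruent to $\beta_t$ modulo $\fb_t$. As these
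have filtration $1$, we have
\begin{equation}\label{eq:a}
\bar a_t\in\beta_t+P\beta_0+\dots+P\beta_{t-1},\qquad
\fb_t=(\bar a_0,\dots,\bar a_{t-1}).
\end{equation}
Let $\tilde2\in\pi_{0,1}(\hR)$ be the lift of $2$, put $b_t=a_t^{h(h+q)}$, and
define
$$
Z=\hR/\tilde2\otimes\hR/a_0\otimes\dots\otimes\hR/a_{q-1},\qquad
K=\hR/b_q\otimes\dots\otimes\hR/b_{q+h-1}.
$$
Both receive canonical maps from $\hR$. Let $z\in\pi_{0,0}(Z)$ be the image of
$1$; we use the same letter for its image in $Z/\tau^h$.

The argument rests on three lemmas.

\begin{lem}\label{lem:lift}
Every $R$-module map $T_h^k(f)\to\Sigma^dR$ is obtained by inverting $\tau$ from
an $\hR$-module map $\hT^k\to\Sigma^{d,h-1}\hR$.
\end{lem}

\begin{lem}\label{lem:extend}
For a suitable ordering of the basis, the map
$\hat\iota\otimes z:\hR\to\hT^k\otimes Z/\tau^h$ extends over $K$.
\end{lem}

\begin{lem}\label{lem:noextend}
The map $\tau^{h-1}z:\hR\to Z/\tau^h$ does not extend over $K$.
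\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:depth}]
Order the basis as in Lemma \ref{lem:extend}, and suppose that $\iota$ has a
retraction. Lift it to $\hat\rho:\hT^k\to\Sigma^{d,h-1}\hR$ by Lemma
\ref{lem:lift}. The class $\hat\rho(\hat\iota)\in\pi_{0,1-h}(\hR)$ becomes $1$
when $\tau$ is inverted, so it equals $\tau^{h-1}$ by Theorem B(b). Composing
the extension of Lemma \ref{lem:extend} with $\hat\rho\otimes1$ extends
$\tau^{h-1}z$ over $K$. This contradicts Lemma \ref{lem:noextend}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lift}]
Since $\Sigma=\Sigma^{1,-1}$, the cofiber of $\hat f$ is built from cells
$\Sigma^{*,0}\hR$. By Lemma \ref{lem:power}(a), $\hT^k$ is therefore built by
finitely many extensions from cells $\Sigma^{e,s}\hR$ with $s\leq h-1$.

For an $\hR$-module $N$, let $\Phi(N)$ be the cofiber of the map of mapping
spectra
$$
\operatorname{map}_{\hR}(N,\Sigma^{d,h-1}\hR)\longrightarrow
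\operatorname{map}_R(\tau^{-1}N,\Sigma^dR).
$$
For $N=\Sigma^{e,s}\hR$ with $s\leq h-1$, the induced map on $\pi_i$ is
$$
\pi_{e-d+i,\;s-(h-1)-i}(\hR)\longrightarrow\pi_{e-d+i}(R).
$$
By Theorem B(b) and (d) it is bijective for $i\geq0$ and injective for $i=-1$.
So $\pi_0\Phi(N)=0$. This condition is preserved by extensions. Hence
$\pi_0\Phi(\hT^k)=0$, which implies the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:extend}]
Write $M=M(f)$ and $l=h+q$. Call a tensor
$\omega=y_q\otimes\dots\otimes y_{q+h-1}$, with $y_t\in L_t$, a \emph{word}.
Call a tensor product of $l$ words a \emph{packet}. By hypothesis we can form
$h^2$ packets without using any basis element twice. Assign $h$ of them to each
$t$ with $q\leq t<q+h$, and let $\iota_t$ be their tensor product. Order the
basis so that
$$
\hat\iota=\iota_q\otimes\dots\otimes\iota_{q+h-1}\otimes\iota',
$$
where $\iota'$ is the tensor product of the unused basis elements.

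\smallskip\emph{Step 1: words.}
We claim that $\fb_{q+h}\,\omega\subseteq\fb_qM^{\otimes h}$ for each word
$\omega$. Put $\omega_t=y_q\otimes\dots\otimes y_{t-1}$. We prove
$\fb_t\omega_t\subseteq\fb_qM^{\otimes(t-q)}$ by induction, starting from the
empty tensor $\omega_q=1$. The inductive hypothesis takes care of
$\fb_t\omega_{t+1}$, and
$$
\beta_t\omega_{t+1}=\omega_t\otimes\beta_ty_t\in\omega_t\otimes\fb_tM
=\fb_t\omega_t\otimes M\subseteq\fb_qM^{\otimes(t+1-q)}.
$$
This proves the claim.

The $E$-module $M^{\otimes h}$ is the quotient of the free module
$\pi_{*,*}(\widehat B^{\otimes h}/\tau)$ by the images of the $h$ maps
$1\otimes\dots\otimes\hat f\otimes\dots\otimes1$. So for $q\leq t<q+h$ we can
write
$$
\bar a_t\,\omega=\omega'+\omega''\qquad\text{in }
\pi_{*,*}(\widehat B^{\otimes h}/\tau),
$$
where $\omega'$ lies in the sum of these images and
$\omega''\in\fb_q\,\pi_{*,*}(\widehat B^{\otimes h}/\tau)$.

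\smallskip\emph{Step 2: packets.}
Let $\Omega$ be a packet and $q\leq t<q+h$. Then $\bar a_t^{\,l}\Omega$ is a
tensor product of $l$ sums of the form $\omega'+\omega''$. Expand this product.
A term with at least $h$ factors of the first kind is a sum of classes coming
from modules $\hat f(J)/\tau$ with $|J|\geq h$. It therefore vanishes in
$\pi_{*,*}(\hT^{hl}/\tau)$. Every other term has at least $q+1$ factors of the
second kind. By \eqref{eq:a},
$$
\fb_q^{\,q+1}\subseteq(\bar a_0^2,\dots,\bar a_{q-1}^2).
$$
So the reduction of $a_t^l\Omega\in\pi_{*,*}(\hT^{hl})$ modulo $\tau$ has the
form $\sum_{s<q}a_s^2\,\theta_s$, with $\theta_s\in\pi_{*,*}(\hT^{hl}/\tau)$.

For any $a\in\pi_{*,*}(\hR)$, multiplication by $a^2$ on $\hR/a$ is null.
Indeed, multiplication by $a$ factors through the projection to the top cell,
and $a$ annihilates that projection. Hence $a_s^2$ acts as zero on $Z$ for
$s<q$. It follows that the map
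$$
a_t^l\Omega\otimes1:Z\longrightarrow\hT^{hl}\otimes Z
$$
becomes null after reducing the target modulo $\tau$. In other words, it is a
multiple of $\tau$.

\smallskip\emph{Step 3: the extension.}
Compose the maps of Step 2 for the $h$ packets in $\iota_t$, and apply Lemma
\ref{lem:power}(b). Since $b_t=a_t^{hl}$, we find that
$$
b_t\iota_t\otimes1:Z\longrightarrow\hT^{h^2l}\otimes Z
$$
is a multiple of $\tau^h$.

Multiplication by $\tau^h$ on $S^{0,0}/\tau^h$ is null. Indeed, it factors
through the top cell, where it is given by an element of
$\pi_{1,-2h-1}(S^{0,0}/\tau^h)$, and Theorem B(c) implies that
$\pi_{*,s}(S^{0,0}/\tau^h)=0$ for $s\leq-h$. So $b_t$ annihilates the map
$\iota_t\otimes1$ on $Z/\tau^h$, and this map extends to
$$
\hR/b_t\otimes Z/\tau^h\longrightarrow\hT^{h^2l}\otimes Z/\tau^h .
$$
Apply these $h$ extensions in succession, tensor with $\iota'$, and use Lemma
\ref{lem:power}(b) again. The result is a map
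$K\otimes Z/\tau^h\to\hT^k\otimes Z/\tau^h$ which extends $\hat\iota\otimes1$.
Its restriction along $z$ is the required extension.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:noextend}]
We first compute $\pi_{*,*}(Z/\tau)$. Let $C2$ and $C\eta$ be the cofibers of
the stable maps $2$ and $\eta$. By Theorem B(a) and (d),
$$
\hR/\tilde2\otimes\hR/a_0\simeq\nu(R\wedge C2\wedge C\eta).
$$
As a $\Gamma$-comodule, $H_*(C2\wedge C\eta)$ is the sub-Hopf algebra
$\F[\xi_1]/(\xi_1^4)$ of $\Gamma$. In the quotient
$\Gamma'=\Gamma/(\xi_1)$ every $\xi_t$ is primitive. By \eqref{eq:cor} and a
further change of rings,
$$
\pi_{*,*}\bigl((\hR/\tilde2\otimes\hR/a_0)/\tau\bigr)
\cong P\otimes\Ext_{\Gamma'}(\F)
=P\bigl[\,[\xi_2],[\xi_3],\dots;\ \beta_1,\beta_2,\dots\bigr],
$$
with $E$ acting through the map induced by $\Gamma\to\Gamma'$. By \eqref{eq:a}
we may replace the polynomial generators $\beta_t$ by the images of the
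$\bar a_t$, for $t\geq1$. Taking the cofibers of $a_1,\dots,a_{q-1}$ gives
\begin{equation}\label{eq:Z}
\pi_{*,*}(Z/\tau)\cong
P\bigl[\,[\xi_2],[\xi_3],\dots;\ \bar a_q,\bar a_{q+1},\dots\bigr],
\end{equation}
with $z$ corresponding to $1$. In particular $b_q,\dots,b_{q+h-1}$ is a regular
sequence on $\pi_{*,*}(Z/\tau)$.

Let $K_i=\hR/b_q\otimes\dots\otimes\hR/b_{q+i-1}$, so that $K_0=\hR$ and
$K_h=K$. Write $[-,-]$ for the bigraded group of $\hR$-module maps. There is an
exact sequence
$$
[K_{i+1},Z/\tau]\longrightarrow[K_i,Z/\tau]
\xrightarrow{\ b_{q+i}\ }[K_i,Z/\tau]\longrightarrow[K_{i+1},Z/\tau].
$$
By induction, $[K_i,Z/\tau]$ is a shift of the quotient of \eqref{eq:Z} by
$(b_q,\dots,b_{q+i-1})$, and $b_{q+i}$ acts injectively on it. So the
restriction $[K_{i+1},Z/\tau]\to[K_i,Z/\tau]$ is zero for $0\leq i<h$.

In view of the cofiber sequence
$$
Z/\tau^{i}\xrightarrow{\ \tau\ }Z/\tau^{i+1}\longrightarrow Z/\tau,
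$$
the restriction to $K_i$ of any map $K_{i+1}\to Z/\tau^{i+1}$ lifts to
$Z/\tau^i$. Applying this for $i=h-1,\dots,0$, we see that every map
$K\to Z/\tau^h$ is null on $\hR$.

It remains to check that $\tau^{h-1}z$ is nonzero in $\pi_{*,*}(Z/\tau^h)$.
Otherwise $\tau^{h-1}z=\tau^hz'$ in $\pi_{*,*}(Z)$ for some
$z'\in\pi_{0,1}(Z)$. The groups \eqref{eq:Z} vanish in negative filtration, so
$\tau:\pi_{*,s+1}(Z)\to\pi_{*,s}(Z)$ is injective for $s\leq0$. Hence
$z=\tau z'$. This is impossible, because $z$ reduces to $1$ in \eqref{eq:Z}.
\end{proof}

\end{document}
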